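\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\QQ}{\mathrm{Q}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\GH}{\mathrm{GH}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\val}{val}
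\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\polylog}{polylog}

\title{A nearly quadratic gap between approximate rank\\ and randomized communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The log-approximate-rank conjecture is false, but it is not known by how much. The counterexample of Chattopadhyay, Mande, and Sherif (JACM'20) has approximate rank $r$ and randomized communication complexity $\Omega(r^{1/4})$. Chattopadhyay, Garg, and Sherif (FSTTCS'21) asked whether this is the worst case, and proposed a candidate for $\Omega(r^{1/3})$. In the other direction, Lovett asked for a protocol of cost $\sqrt{r}\cdot\polylog(r)$.

We construct total boolean functions that require $r^{1/2-o(1)}$ bits, so the exponent in Lovett's problem cannot be lowered. We also obtain total functions that require $r^{1/3-o(1)}$ qubits without prior entanglement. For the approximate $\gamma_2$ norm we determine the worst case: the quadratic upper bound of Linial and Shraibman on randomized communication is tight for total functions, up to a constant factor. All three results come from one method for removing the promise from a partial function, which hides a certificate of the promise in disjoint affine subspaces.
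\end{abstract}

\section{Introduction}
A basic goal of communication complexity is to understand how well the cost of a two-party function is predicted by the linear algebra of its matrix. For protocols that may err, the natural predictor is the \emph{approximate rank}. Given a total function $F:\cX\times\cY\to\{0,1\}$, let $\rank_\eps(F)$ be the least rank of a real matrix that is entrywise within $\eps$ of $F$. The randomized communication complexity $\RR(F)$ is at most linear in $r=\rank_{1/3}(F)$, and the \emph{log-approximate-rank conjecture} \cite{LeeS09} predicted that it is polylogarithmic. After proving a square-root bound for deterministic protocols and exact rank \cite{Lov16}, Lovett proposed a first step towards the conjecture.

\begin{problem}[{\cite[Problem 6.1]{Lov14}}]\label{prob:lovett}
Does every boolean function of approximate rank $r$ have a randomized protocol of cost $\sqrt{r}\cdot\polylog(r)$?
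\end{problem}

G\'al and Syed \cite{GS19} gave a positive answer for quantum protocols. The conjecture itself was refuted by Chattopadhyay, Mande, and Sherif \cite{CMS20}, whose sink function satisfies $\RR(F)=\Omega(r^{1/4})$. The same function requires $\Omega(r^{1/12})$ qubits \cite{ABT19,SdW19}. Chattopadhyay, Garg, and Sherif then asked whether stronger counterexamples exist.

\begin{problem}[\cite{CGS21}]\label{prob:cgs}
Is $\RR(F)=O(r^{1/4})$ for every total function $F$ of approximate rank $r$?
\end{problem}

They showed that unions of random subspaces reach the exponent $1/3$ in the analogous question for parity decision trees, and stated a conjecture under which the same holds for communication. We know of no exponent above $1/4$ for communication in the literature.

\subsection{Hiding a certificate}
The exponent $1/2$ is suggested by the gap-Hamming problem. Two $n$-bit strings are promised to be at distance $n/2\pm\Theta(\sqrt n)$, and the players must find the sign. This takes $\Omega(n)$ bits \cite{CR12,RY22}. Yet on the promise, the answer is an affine function of the distance, whose Fourier coefficients have total size $O(\sqrt n)$. A total function with these parameters would have approximate rank $O(n^2)$.

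To obtain a total function, we give the players shares of a certificate that the promise holds, and declare the answer to be $0$ when the certificate is wrong. The certificate must be cheap to test. It must also keep the answer secret, although the obvious way to certify the promise is to compute the distance.

We meet both demands using an encoding that resembles a construction of Hatami, Hosseini, Lovett, and Ostuni \cite{HHLO24}. Their \emph{subspace addressing} function encodes an address by membership in one of many disjoint affine subspaces, chosen so that each nonzero parity is constant on very few of them. The Fourier expansion stays under control, while no single parity query says much about the address. They used this to rule out a greedy approach to the log-rank conjecture for XOR functions. We store every wire of a circuit in a similar way, though our family of subspaces is algebraic and theirs is random.

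\subsection{Reaching the root of approximate rank}
Our first result answers Problem~\ref{prob:cgs} negatively and passes the conjectured exponent $1/3$. It also shows that a positive answer to Problem~\ref{prob:lovett} would have the optimal exponent. Here $\QQ$ denotes quantum communication complexity with public coins and without prior entanglement.

\begin{theorem}[Informal version of Theorem~\ref{thm:rank}]\label{thm:rankinf}
Fix $0<\eps<1/2$. There are total functions $F$ and $F'$ of arbitrarily large approximate rank such that
\[
\RR(F)\ge \rank_\eps(F)^{1/2-o(1)}\qquad\text{and}\qquad \QQ(F')\ge \rank_\eps(F')^{1/3-o(1)}.
\]
\end{theorem}

\begin{remark}
On $N$-bit inputs, the sink function has polynomial approximate rank and requires $\Theta(\sqrt N)$ bits, and \cite{CGS21} also asked whether this gap can be widened. Our functions have polynomial approximate rank and require $N^{1-o(1)}$ bits or qubits, respectively.
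\end{remark}

Certificates have been used to remove promises before. The closest work is that of Gavinsky \cite{Gav26}, who combined cheat sheets \cite{ABB16} with the fully linear PCPs of Boneh et al.~\cite{BBC19} to separate quantum from randomized communication for a total function. Le Gall \cite{LG26} gave a general conversion of this kind, and Wang and Wu \cite{WW26} applied the method to monochromatic rectangles. We follow these papers in testing a shared certificate by linear queries. They hide the certificate in a table, which needs about as many cells as the desired lower bound, since the players could otherwise try every cell. Summing over $n$ cells does not fit in a Fourier budget of $\sqrt n$. We therefore use a single certificate and make it zero-knowledge.

\subsection{Reaching the square of the factorization norm}
Let $\gamma_2^\eps(F)$ be the least $\gamma_2$ norm of a matrix that is entrywise within $\eps$ of $F$. This is the standard convex relaxation of approximate rank. Linial and Shraibman \cite{LS09} proved that every nonconstant $F$ satisfies
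\begin{equation}\label{eq:LS}
\RR(F)=O\big(\gamma_2^{1/3}(F)^2\big).
\end{equation}
Gap-Hamming shows that the square is needed for partial functions, if the approximating matrix is unconstrained outside the promise. For total functions, the sink function gives a linear lower bound, and the candidates of \cite{CGS21} would give no more. We close this gap.

\begin{theorem}[Informal version of Theorem~\ref{thm:norm}]\label{thm:norminf}
There are total functions $F$ of arbitrarily large communication complexity with
\[
\RR(F)=\Theta\big(\gamma_2^{1/3}(F)^2\big).
\]
\end{theorem}

\paragraph{Overview.} Section~\ref{sec:prelim} fixes conventions and collects known facts. Section~\ref{sec:total} shows how to remove a promise. Theorem~\ref{thm:rankinf} is proved in Section~\ref{sec:rank} and Theorem~\ref{thm:norminf} in Section~\ref{sec:norm}. Section~\ref{sec:conc} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

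\paragraph*{Boolean analysis.}
The \emph{spectral norm} of $\phi:\F_2^N\to\mathbb{R}$ is the sum of the absolute values of its Fourier coefficients. It is subadditive and submultiplicative, and it does not increase when $\phi$ is composed with an affine map. The indicator of an affine subspace has spectral norm $1$. A \emph{$(\delta,L)$-test} for a set $S\subseteq\F_2^N$ is a function $\phi$ of spectral norm at most $L$ with $|\phi-\one_S|\le\delta$ everywhere.

All our finite fields have characteristic two, and ``linear'' and ``affine'' refer to $\F_2$ unless another field is named. For a field element $a$ we write $\chi(a)=(-1)^{\Tr(a)}$. Logarithms are in base two.

\begin{fact}[\cite{BS92,Gro97}]\label{fact:sparse}
A function on $\F_2^N$ of spectral norm $L$ is pointwise within $\eps$ of a linear combination of $O(L^2N/\eps^2)$ characters.
\end{fact}

The norm $\gamma_2(M)$ is the minimum of $\max_{i,j}\|u_i\|_2\|v_j\|_2$ over all factorizations $M_{ij}=\langle u_i,v_j\rangle$. Our matrices have rows $(x,X)$, columns $(y,Y)$, and entries of the form $\phi(x,y,X+Y)$. Each character of $\phi$ contributes a sign matrix of rank one. Hence the $\gamma_2$ norm is at most the spectral norm of $\phi$, and the rank is at most the number of characters.

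\paragraph*{Communication complexity.}
We use protocols in which the players alternate for $c$ rounds, sending one bit or qubit per round. The last bit, or the measurement of the last qubit, is the answer. This convention changes costs by at most a constant factor. Both $\RR$ and $\QQ$ allow public coins and error $1/3$, and $\CC$ stands for either of them. On $n$-bit inputs, $\CC(f)\le 2n+2$. When we speak of the expected output of a protocol, the answers $1$ and $0$ count as $+1$ and $-1$.

\begin{fact}[\cite{Yao93,Kre95}]\label{fact:vectors}
For either model and each $c$, there are $d\le 2\cdot4^c$ and sets $\cA,\cB\subseteq[-1,1]^d$ with the following property. On any finite input sets, the matrices of expected outputs of $c$-round protocols without coins are exactly the matrices $(\langle a_x,b_y\rangle)_{x,y}$ with $a_x\in\cA$ and $b_y\in\cB$.
\end{fact}

Indeed, a classical strategy is described by the indicator vector of the transcripts consistent with it, where Alice's vector is also signed by the answer. A quantum protocol ends in a state $\sum_{\tau\in\{0,1\}^c}A_\tau\otimes|\tau_c\rangle\otimes B_\tau$, where $A_\tau$ and $B_\tau$ have norm at most $1$ and depend only on Alice's and Bob's unitaries, respectively. The coordinates are then, up to sign, the real and imaginary parts of $\langle A_\tau,A_{\tau'}\rangle$ and $\langle B_\tau,B_{\tau'}\rangle$ for $\tau_c=\tau'_c$. Note that $|\langle a,b\rangle|\le1$ for all $a\in\cA$ and $b\in\cB$.

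For a real matrix $W$, let $\|W\|_1=\sum_{x,y}|W_{xy}|$ and
\[
\val_c(W)=\sup_{a_x\in\cA,\ b_y\in\cB}\ \sum_{x,y}W_{xy}\langle a_x,b_y\rangle .
\]
A \emph{witness} for a function $f$ with values in $\{0,1,*\}$ is a matrix $W$ with $\|W\|_1=1$ that is nonnegative on $f^{-1}(1)$, nonpositive on $f^{-1}(0)$, and zero on $f^{-1}(*)$. The two parts of the next fact follow from the minimax theorem and from error reduction, respectively.

\begin{fact}\label{fact:minimax}
If $1\le c<\CC(f)$, then $f$ has a witness $W$ with $\val_c(W)\le1/3$. Conversely, if $f$ has a witness $W$ with $\val_c(W)\le1/2$, then $\CC(f)=\Omega(c)$.
\end{fact}

We also use the following consequence of Cauchy--Schwarz and Parseval.

\begin{fact}\label{fact:fiber}
For any $a,b:\F_2^N\to[-1,1]^d$, the function $\sigma\mapsto\E_X\langle a(X),b(X+\sigma)\rangle$ has spectral norm at most $d$.
\end{fact}

\paragraph*{Gap-Hamming.}
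For $x,y\in\F_2^n$, let $\cor(x,y)=\sum_i(-1)^{x_i+y_i}$. The partial function $\GH_{n,k}$ equals $1$ if $\cor(x,y)=k$ and $0$ if $\cor(x,y)=-k$, and is undefined otherwise. On its domain it agrees with
\begin{equation}\label{eq:linear}
\Lambda_{n,k}(x,y)=\frac12+\frac{\cor(x,y)}{2k},
\end{equation}
which has spectral norm at most $n/k$ for $1\le k\le n$.

\begin{fact}[Rao and Yehudayoff \cite{RY22}]\label{fact:RY}
There is a constant $\alpha_0\in(0,1)$ such that $\RR(\GH_{n,k})=\Omega(n)$ for all large even $n$ and all even $k$ with $0<k<\alpha_0\sqrt n$.
\end{fact}

The quantum bound we need is essentially due to Razborov \cite{Raz03}. We include a proof for this exact promise.

\begin{fact}\label{fact:quantum}
If $8$ divides $n$, then $\QQ(\GH_{n,2})=\Omega(n)$.
\end{fact}
\begin{proof}
Take a $c$-round protocol, and let $H(z)$ be its expected output on $(x,x+z)$ for uniform $x$. By Facts~\ref{fact:vectors} and~\ref{fact:fiber}, $H$ has spectral norm at most $2\cdot4^c$. Let $\ell=n/4-1$. Given $w\in\{0,1\}^\ell$, draw $z$ in independent blocks of four bits. Block $i\le\ell$ is uniform of weight $1+2w_i$, and the last block is $1100$. Let $P(w)=\E H(z)\in[-1,1]$. Then $P(w)\ge1/3$ when $|w|=(\ell-1)/2$, and $P(w)\le-1/3$ when $|w|=(\ell+1)/2$.

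A character on $j$ bits of block $i$ has mean $(1-j/2)(-1)^{jw_i}$. This depends on $w_i$ only for odd $j$, in which case its absolute value is $1/2$. Thus $\sum_T2^{|T|}|\widehat P(T)|\le2\cdot4^c$, and truncating $P$ at degree $2c+10$ changes it by less than $1/100$. Symmetrizing gives a univariate polynomial of degree at most $2c+10$ that is bounded by $2$ on $\{0,\dots,\ell\}$ and changes by at least $1/2$ between the two middle integers. Any polynomial with these two properties has degree $\Omega(\ell)$ \cite{Pat92,NW99}.
\end{proof}

\paragraph*{Rademacher averages.}
Below, $\epsilon_i$ and $\epsilon_{il}$ are independent uniform signs.

\begin{fact}[Vector contraction \cite{Mau16}]\label{fact:maurer}
Let $T$ be countable. For finitely many $i$, let $\psi_i:T\to\mathbb{R}$ and $\phi_i:T\to\mathbb{R}^d$ satisfy $|\psi_i(t)-\psi_i(t')|\le\|\phi_i(t)-\phi_i(t')\|_2$ for all $t,t'\in T$. Then
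\[
\E\sup_{t}\sum_i\epsilon_i\psi_i(t)\le\sqrt2\;\E\sup_t\sum_{i,l}\epsilon_{il}\,\phi_i(t)_l .
\]
\end{fact}

\section{One hidden certificate}\label{sec:total}
This section turns a partial function into a total function that is at least as hard, up to a constant factor. The statement needs two definitions.

Let $\K$ be the field of size $q=2^m$. A \emph{$\K$-circuit} of size $s$ computes values $w_1,\dots,w_s\in\K$ from a binary string $z$. Each $w_i$ is an affine function of $z$, the sum or product of two earlier values, or an earlier value raised to a power of two. The circuit \emph{accepts} $z$ if $w_s=0$. In particular, a boolean circuit with XOR, AND, and constant gates is a $\K$-circuit.

Identify $\F_2^\Delta$ with the polynomials in $\F_2[T]$ of degree less than $\Delta$. A \emph{product code} of order $\Delta$ and length $N_0$ is a bilinear map $\Pi:\F_2^\Delta\times\F_2^\Delta\to\F_2^{N_0}$ such that the polynomial $PP'$ is a linear function of $\Pi(P,P')$. Its \emph{graph} is the set of all triples $(P,P',\Pi(P,P'))$.

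\begin{theorem}\label{thm:total}
Let $\CC\in\{\RR,\QQ\}$, let $U,U'\subseteq\F_2^n$, and let $f:U\times U'\to\{0,1,*\}$ have $\CC(f)\ge2$. Suppose that $m\ge60n$, and that a $\K$-circuit of size $s$ accepts $(x,y)\in U\times U'$ exactly when $f(x,y)\ne*$. Then there is $\Delta$ with $m\le\Delta=O(ms^4)$ for which the following holds. For every product code $\Pi$ of order $\Delta$ and length $N_0$, there are $N=N_0+O(ms^2)$ and sets
\[
S\subseteq\F_2^{2n+N},\qquad \cX\subseteq U\times\F_2^N,\qquad \cY\subseteq U'\times\F_2^N
\]
such that:
\begin{enumerate}
\item[(a)] If the graph of $\Pi$ has a $(\delta,L)$-test, then so does $S$.
\item[(b)] If $(x,X)\in\cX$, $(y,Y)\in\cY$, and $(x,y,X+Y)\in S$, then $f(x,y)\neq*$.
\item[(c)] The total function $F:\cX\times\cY\to\{0,1\}$ given by
\[
F\big((x,X),(y,Y)\big)=\begin{cases}f(x,y)&(x,y,X+Y)\in S\\0&\text{otherwise}\end{cases}
\]
satisfies $\CC(F)=\Omega(\CC(f))$.
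\end{enumerate}
\end{theorem}

The set $S$ will contain certificates for every $z=(x,y)$, including those outside the promise. These fake certificates let the players simulate real ones without communicating. They are also much rarer than real ones, so a sparse random choice of rows and columns avoids all entries that violate (b). Having two indistinguishable modes, one sound and one simulatable, is an idea from the proofs of Groth, Ostrovsky, and Sahai \cite{GOS12}.

We start with the encoding of a single value.

\begin{example}[Subspace encoding]\label{ex:enc}
Partition $\K^3$ into the affine subspaces
\[
A_{w,\alpha}=\{(\alpha,\beta,\alpha\beta+w):\beta\in\K\},\qquad w,\alpha\in\K.
\]
The encodings of the address $w$ are the points of $\Enc(w)=\bigcup_\alpha A_{w,\alpha}$. In other words, $(\alpha,\beta,\gamma)$ encodes $\alpha\beta+\gamma$.
\end{example}

This is also a form of inner-product masking \cite{DF12}, and small-bias encodings were used against bounded communication in \cite{GIM16}. The next claim is our counterpart of the property in \cite{HHLO24} that a parity is constant on few of the subspaces.

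\begin{claim}\label{claim:bias}
Let $\Psi$ be an affine map from $\K^{3l}$ to a binary vector space, and let $w_1,\dots,w_l\in\K$. The mean of any character of $\Psi(\omega)$ changes by at most $1/q$ when a uniform $\omega\in\K^{3l}$ is replaced by a uniform $\omega\in\Enc(w_1)\times\dots\times\Enc(w_l)$.
\end{claim}
\begin{proof}
Up to sign, a character of $\Psi(\omega)$ is a character of $\omega$. By independence, it suffices to bound the mean of a nontrivial character $\chi(a\alpha+b\beta+c\gamma)$ on $\Enc(w)$. If $b=c=0$, the mean is zero because $\alpha$ is uniform. Otherwise the character is balanced on $A_{w,\alpha}$ unless $b+c\alpha=0$, which holds for at most one $\alpha$.
\end{proof}

A \emph{record} is a string $p=(z,(\alpha_i,\beta_i,\gamma_i)_{i\le s})\in\F_2^{2n}\times\K^{3s}$. It is \emph{valid} if the circuit accepts $z$ and the $i$-th triple encodes $w_i(z)$ for each $i$. Validity can be read from the kernel of a small matrix.

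\begin{claim}\label{claim:matrix}
There is a matrix $B(p)$ over $\K$, with $O(s)$ rows and columns and with entries affine in $p$, whose kernel has dimension $1$ over $\K$ if $p$ is valid and $0$ otherwise.
\end{claim}
\begin{proof}
Substitute $\alpha_i\beta_i+\gamma_i$ for $w_i$ in the $s$ gate equations and in $w_s=0$. The resulting equations $E_1(p)=\dots=E_{s+1}(p)=0$ hold exactly when $p$ is valid. Raising to a power of two is both linear and multiplicative. Hence each $E_j$ is a sum of at most six terms, and each term $\mu$ is a product $\ell_{\mu,1}(p)\cdots\ell_{\mu,4}(p)$ of four affine functions, some of which may be constant.

Introduce an unknown $\kappa_0$ and four unknowns $\kappa_{\mu,1},\dots,\kappa_{\mu,4}$ for each term, and write $\kappa_{\mu,0}=\kappa_0$. Let $B(p)$ be the matrix of the system
\[
\kappa_{\mu,i}=\ell_{\mu,i}(p)\,\kappa_{\mu,i-1}\quad\text{for all }\mu\text{ and }1\le i\le4,\qquad\quad \sum_{\mu\text{ in }E_j}\kappa_{\mu,4}=0\quad\text{for all }j.
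\]
The first group of equations determines all unknowns from $\kappa_0$. The second then says that $\kappa_0E_j(p)=0$ for all $j$.
\end{proof}

\paragraph*{The certificate.}
Let $e$ be the number of columns of $B(p)$, and let $h=s+1$. Consider a record $p$ and a list
\[
\zeta=(a_i,u_i,v_i)_{i\le h},\qquad a_i\in\K,\quad u_i,v_i\in\K^e.
\]
Put $t_i=B(p)u_i$, and let $\xi$ list the entries of $B(p)$ and of $t_1,\dots,t_h$. Pad $\xi$ and $\zeta$ with zeros to a common length of $M=O(s^2)$ field elements. Represent the elements of $\K$ by polynomials of degree less than $m$, let $\Delta=2mM^2$, and set
\[
P_\xi=\sum_{i=0}^{M-1}\xi_i(T)\,T^{2mi},\qquad P'_\zeta=\sum_{j=0}^{M-1}\zeta_j(T)\,T^{2mMj}.
\]
The polynomials $\xi_i(T)\zeta_j(T)$ occupy disjoint blocks of coefficients in $P_\xi P'_\zeta$. So every product $\xi_i\zeta_j\in\K$ is a linear function of $\Pi(P_\xi,P'_\zeta)$. Define
\[
\sigma(p,\zeta)=\Big((\alpha_i,\beta_i,\gamma_i)_{i\le s},\ \zeta,\ (t_i)_{i\le h},\ \Pi(P_\xi,P'_\zeta)\Big)\in\F_2^N
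\]
and, with $z$ denoting the first part of $p$,
\[
S=\big\{(z,\sigma(p,\zeta))\ :\ v_i+a_iu_i\in\ker B(p)\text{ for all }i\le h\big\}.
\]
The certificate contains products between $\xi$ and $\zeta$ only. In particular, we do not include $\alpha_i\beta_i$ or $a_iu_i$.

\begin{claim}\label{claim:test}
If the graph of $\Pi$ has a $(\delta,L)$-test, then so does $S$.
\end{claim}
\begin{proof}
Parse an arbitrary string as $(p,\zeta,(t_i),Z)$, and form $\xi$ from $B(p)$ and the given $t_i$. The string lies in $S$ if and only if
\[
Z=\Pi(P_\xi,P'_\zeta),\qquad\text{and}\qquad t_i=B(p)u_i,\quad B(p)v_i=a_it_i\quad\text{for all }i.
\]
The first condition says that an affine image of the string lies in the graph. When it holds, each product in the other conditions is a linear function of $Z$, so those conditions can be replaced by linear equations. Compose the test for the graph with the affine map, and multiply by the indicator of these equations.
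\end{proof}

For accepted $z$, let $G_z$ be the set of strings $\sigma(p,\zeta)$ with $(z,\sigma(p,\zeta))\in S$ and $p$ a valid record for $z$. These are the real certificates.

\begin{claim}\label{claim:count}
All sets $G_z$ have the same size $g\ge q$. If $z$ is rejected, then exactly $g/q$ strings $\sigma$ satisfy $(z,\sigma)\in S$.
\end{claim}
\begin{proof}
The map $(p,\zeta)\mapsto(z,\sigma(p,\zeta))$ is injective, and a record $p$ admits $(q^{e+1}|\ker B(p)|)^h$ lists $\zeta$. An accepted $z$ has $q^{2s}$ valid records, so $g=q^{2s+(e+2)h}$. A rejected $z$ has $q^{3s}$ records, none of them valid. This gives $q^{3s+(e+1)h}=gq^{s-h}=g/q$ strings.
\end{proof}

Next we define the simulation. Let $\omega$ consist of uniform triples $(\alpha_i,\beta_i,\gamma_i)_{i\le s}$ and uniform $(a_i,u_i)_{i\le h}$. Put $v_i=a_iu_i$, let $p$ be $z$ followed by the triples, and let $\sigma_\omega(z)=\sigma(p,\zeta)$.

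\begin{claim}\label{claim:sim}
For each $\omega$, the map $z\mapsto\sigma_\omega(z)$ is affine. For each accepted $z$, the means of any character at $\sigma_\omega(z)$ and at a uniform element of $G_z$ differ by at most $2/q$.
\end{claim}
\begin{proof}
For fixed $\zeta$, the vectors $t_i$ and $\xi$ are affine in $p$, and hence so is $\sigma(p,\zeta)$. This proves the first statement. For the second, we move from $G_z$ to the simulation in two steps.

\smallskip\noindent\textbf{Step 1: changing $\zeta$.}
Fix a valid record $p$ and a vector $\kappa$ spanning $\ker B(p)$. Draw uniform $u'_i\in\K^e$ and, independently, triples $(a_i,b_i,c_i)\in\K^3$. Set
\[
u_i=u'_i+b_i\kappa,\qquad v_i=a_iu'_i+c_i\kappa,\qquad\text{so that}\qquad v_i+a_iu_i=(a_ib_i+c_i)\kappa .
\]
If the triples are uniform in $\K^3$, then $\zeta$ is uniform among the lists that $p$ admits. If they are uniform in $\Enc(0)$, then $(a_i,u_i)$ is uniform and $v_i=a_iu_i$, as in the simulation. Now fix the $u'_i$. Since $t_i=B(p)u'_i$, the vector $\xi$ does not depend on the triples, while $\zeta$ is affine in them. Thus $\sigma(p,\zeta)$ is affine in the triples. By Claim~\ref{claim:bias}, this step changes the mean of a character by at most $1/q$.

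\smallskip\noindent\textbf{Step 2: changing $p$.}
The list $\zeta$ is now independent of $p$, so we may fix it. Then $\sigma(p,\zeta)$ is affine in the triples of $p$, which are uniform in $\prod_i\Enc(w_i(z))$. By Claim~\ref{claim:bias}, making them uniform in $\K^{3s}$ costs at most another $1/q$.
\end{proof}

Let $c=\CC(f)-1$, so that the dimension in Fact~\ref{fact:vectors} satisfies $d\le2^{4n+5}$. Take a witness $\nu$ for $f$ with $\val_c(\nu)\le1/3$. Define a matrix with rows $U\times\F_2^N$ and columns $U'\times\F_2^N$ by
\begin{equation}\label{eq:W}
W_{(x,X),(y,Y)}=\frac{\nu_{xy}}{2^Ng}\cdot\one[X+Y\in G_{(x,y)}],
\end{equation}
where the entry is zero if $f(x,y)=*$. Then $\|W\|_1=1$.

\begin{claim}\label{claim:value}
$\val_c(W)\le\val_c(\nu)+2d/q$.
\end{claim}
\begin{proof}
Fix vectors $a(x,X)\in\cA$ and $b(y,Y)\in\cB$. For $z=(x,y)$, let $H_z(\sigma)=\E_X\langle a(x,X),b(y,X+\sigma)\rangle$. By Fact~\ref{fact:fiber} and Claim~\ref{claim:sim}, the value of these vectors on $W$ is
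\[
\sum_z\nu_z\,\E_{\sigma\in G_z}H_z(\sigma)\le\E_\omega\sum_z\nu_z\,H_z(\sigma_\omega(z))+\frac{2d}{q}.
\]
Since $\sigma_\omega$ is affine, we can write $\sigma_\omega(x,y)=\sigma'_\omega(x)+\sigma''_\omega(y)$. After shifting $X$, the first term on the right becomes
\[
\E_{\omega,X}\sum_{x,y}\nu_{xy}\,\big\langle a(x,X+\sigma'_\omega(x)),\ b(y,X+\sigma''_\omega(y))\big\rangle .
\]
For fixed $\omega$ and $X$, the first vector depends only on $x$ and the second only on $y$. So the sum is at most $\val_c(\nu)$.
\end{proof}

It remains to discard the fake certificates of rejected inputs. Random subsampling is known to preserve the value of sufficiently dense constraint satisfaction problems \cite{FS02,BHHS11}. We need a version whose error does not depend on the size of the matrix.

\begin{lemma}\label{lem:sample}
Let $c$ and $d$ be as in Fact~\ref{fact:vectors}. Let $W$ be a matrix with $\|W\|_1=1$ and $\val_c(W)\le2/5$. Suppose that the Euclidean norms of its rows sum to at most $g^{-1/2}$, and likewise for its columns. Suppose that some zero entries of $W$ are marked, at most $g_0$ in each row, where $g_0\ge1$. If $g\ge10^9d^3g_0$, then $W$ has a nonzero submatrix $W'$ with no marked entry and $\val_c(W')\le\|W'\|_1/2$.
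\end{lemma}
\begin{proof}
We first sample the rows of an arbitrary matrix $V$. Let $\delta_i$ be independent bits of mean $\theta$, and let $V'_{ij}=\delta_iV_{ij}/\theta$. Write $t_+=\max(t,0)$. For the value defined by any nonempty $\cA,\cB\subseteq[-1,1]^d$, we claim that
\begin{equation}\label{eq:onestep}
\E\big(\val(V')-\val(V)\big)_+\le3d^{3/2}\theta^{-1/2}\sum_j\Big(\sum_iV_{ij}^2\Big)^{1/2}.
\end{equation}
The function $H(w)=\sup_{a\in\cA}\langle a,w\rangle$ is positively homogeneous and $\sqrt d$-Lipschitz. For a choice $b=(b_j)$ of column vectors, put $w_i(b)=\sum_jV_{ij}b_j$. Then $\val(V)$ is the supremum of $\sum_iH(w_i(b))$ over $b_j\in\cB$, and similarly for $V'$. Therefore
\[
\val(V')-\val(V)\le\frac1\theta\sup_b\sum_i(\delta_i-\theta)H(w_i(b)).
\]
Enlarge the supremum to all $b_j\in[-1,1]^d$. It is then nonnegative, as $b=0$ is allowed, and by continuity it can be restricted to rational points. Symmetrization and Fact~\ref{fact:maurer} bound the expectation of the right side by
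\begin{align*}
\frac2\theta\,\E\sup_b\sum_i\epsilon_i\delta_iH(w_i(b))
&\le\frac{2\sqrt{2d}}{\theta}\,\E\sup_b\sum_{i,j,l}\epsilon_{il}\delta_iV_{ij}b_{jl}\\
&=\frac{2\sqrt{2d}}{\theta}\sum_{j,l}\E\Big|\sum_i\epsilon_{il}\delta_iV_{ij}\Big|
\le\frac{2\sqrt{2d}}{\theta}\cdot d\sum_j\Big(\theta\sum_iV_{ij}^2\Big)^{1/2}.
\end{align*}
This proves \eqref{eq:onestep}.

Now let $\theta=1/(100g_0)$. Sample the rows of $W$ in this way, then sample the columns, and call the result $W^*$. The first step preserves the expected sum of the row norms. Applying \eqref{eq:onestep} and its transpose gives
\[
\E\big(\val_c(W^*)-\val_c(W)\big)_+\le6d^{3/2}(\theta g)^{-1/2}\le0.002 .
\]
The same argument for the matrix $(|W_{ij}|)$, with $\cA=\{-1\}$ and $\cB=\{1\}$, gives $\E(1-\|W^*\|_1)_+\le0.002$.

Call a row \emph{spoiled} if it has a marked entry in a sampled column. A nonzero entry of $W$ is unmarked. So, conditioned on its row and column being sampled, its row is spoiled with probability at most $\theta g_0$. Hence the spoiled rows of $W^*$ have expected $\ell_1$ mass at most $0.01$.

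Fix an outcome in which these three nonnegative quantities sum to at most $0.014$. Keep the sampled columns and the sampled unspoiled rows. Since $|\langle a,b\rangle|\le1$, deleting rows changes $\val_c$ by at most their mass. The resulting submatrix of $W^*$ has value at most $0.414$ and mass at least $0.986$. It equals $\theta^{-2}W'$ for a submatrix $W'$ of $W$ with no marked entry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:total}]
Part (a) is Claim~\ref{claim:test}. Let $W$ be the matrix in \eqref{eq:W}. By Claim~\ref{claim:value}, $\val_c(W)\le2/5$. Row $(x,X)$ has Euclidean norm at most $2^{-N}g^{-1/2}\sum_y|\nu_{xy}|$, so the row norms sum to at most $g^{-1/2}$. The same holds for the columns.

Mark the entries with $(x,y,X+Y)\in S$ and $f(x,y)=*$. By Claim~\ref{claim:count}, each row has at most $g_0=2^ng/q\ge1$ of them. Moreover,
\[
g/g_0=2^{m-n}\ge2^{59n}\ge10^9\cdot2^{12n+15}\ge10^9d^3.
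\]
Let $\cX$ and $\cY$ be the rows and columns of the submatrix $W'$ from Lemma~\ref{lem:sample}. It has no marked entry, which is (b). Finally, $W'/\|W'\|_1$ is a witness for $F$ of value at most $1/2$, so (c) follows from Fact~\ref{fact:minimax}.
\end{proof}

\begin{remark}\label{rmk:product}
If a real function $\Lambda$ agrees with $f$ on its domain, then (b) gives $F=\Lambda(x,y)\cdot\one_S(x,y,X+Y)$ on all of $\cX\times\cY$. Also, by repeating rows and columns we may regard $F$ as defined on all pairs of $(n+N)$-bit strings. This changes none of the measures we study.
\end{remark}

\section{Short certificates}\label{sec:rank}
Fact~\ref{fact:sparse} charges for the length of the input, so a good bound on approximate rank needs certificates of nearly linear length. In this section we construct them and prove the precise form of Theorem~\ref{thm:rankinf}.

\begin{theorem}\label{thm:rank}
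For infinitely many $n$, there are total functions $F$ and $F'$ on $n^{1+o(1)}$-bit inputs such that $\RR(F)=\Omega(n)$ and $\QQ(F')=\Omega(n)$, while for every fixed $\eps>0$,
\[
\rank_\eps(F)\le n^{2+o(1)}\qquad\text{and}\qquad\rank_\eps(F')\le n^{3+o(1)}.
\]
\end{theorem}

Each gate of a $\K$-circuit costs at least $n$ bits of certificate, so we can afford only $n^{o(1)}$ gates. We therefore pack $n$ bits into each field element. The packing is a tensor product of reverse multiplication-friendly embeddings in the sense of \cite{CCXY18}.

\begin{lemma}\label{lem:circuit}
Let $n=2^{l^2}$ with $l$ large. There is $m$ with $60n\le m\le n^{1+o(1)}$ such that, for every $k$, some $\K$-circuit of size $n^{o(1)}$ accepts exactly the domain of $\GH_{n,k}$.
\end{lemma}
\begin{proof}
Let $b=2^l$, so that $n=b^l$. By the prime number theorem, there are distinct primes $m_1,\dots,m_l$ in $[4lb,8lb]$. Their product $m$ lies between $(4l)^ln$ and $(8l)^ln$, as required. Let $\K_j=\F_2(\theta_j)$ be the subfield of $\K$ of degree $m_j$.

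Fix distinct irreducible polynomials $f_1,\dots,f_b\in\F_2[T]$ of degree $2l$. For $a\in\F_2^b$, take the polynomial of degree less than $2lb$ that is congruent to $a_i$ modulo $f_i$ for all $i$, and let $\phi_j(a)\in\K_j$ be its value at $\theta_j$. The map $\phi_j$ is linear and injective. A product of two such polynomials has degree less than $m_j$, so it can be recovered linearly from its value at $\theta_j$. Hence there is a linear map $\rho_j:\K_j\to\K_j$ with
\[
\rho_j\big(\phi_j(a)\phi_j(a')\big)=\phi_j(a\wedge a'),
\]
where $\wedge$ is the entrywise product. View $\F_2^n$ as $(\F_2^b)^{\otimes l}$, and define a linear map $\Phi:\F_2^n\to\K$ by $\Phi(a^1\otimes\dots\otimes a^l)=\prod_j\phi_j(a^j)$. It sends the all-ones vector to $1$.

Every linear map $L:\K_j\to\K_j$ has the form $L(y)=\sum_{i<m_j}c_iy^{2^i}$ with $c_i\in\K_j$. Choose $e_i$ congruent to $i$ modulo $m_j$ and to $0$ modulo $m/m_j$, and put $\widetilde L(w)=\sum_ic_iw^{2^{e_i}}$ for $w\in\K$. This map takes $O(lb)$ gates. On a product $y_1\cdots y_l$ with $y_1\in\K_1,\dots,y_l\in\K_l$, it replaces $y_j$ by $L(y_j)$ and keeps the other factors. We can therefore perform the following operations on packed vectors, each with $O(l^2b)$ gates.
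\begin{enumerate}
\item[(a)] Constants and entrywise XOR, since $\Phi$ is linear.
\item[(b)] Entrywise AND, since $\Phi(a\wedge a')=\widetilde\rho_1\cdots\widetilde\rho_l\big(\Phi(a)\Phi(a')\big)$. Indeed, both sides are bilinear and they agree on pure tensors.
\item[(c)] Permuting the positions, indexed by $\{0,1\}^{l^2}$, by flipping one bit of the index. This acts as a permutation $\pi$ on a single tensor factor $j$, so we apply $\widetilde L$ for a linear $L$ with $L\phi_j=\phi_j\pi$.
\end{enumerate}

Start from the input gate $\Phi(x+y)$. Store a binary counter at each position, using $l^2+1$ packed vectors, with the initial counters equal to the bits of $x+y$. For each of the $l^2$ index bits in turn, add to every counter the counter at the position with that bit flipped. Afterwards every counter equals the weight of $x+y$. Compare it with $(n-k)/2$ and $(n+k)/2$, producing the all-zeros vector if it equals one of them and the all-ones vector otherwise. This takes $O(l^4)$ operations, hence $O(l^62^l)=n^{o(1)}$ gates.
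\end{proof}

We next need a product code. The simplest one is the tensor product, familiar from the Hadamard-based PCP \cite{ALM98}. It is tested by the following function.

\begin{claim}\label{claim:rankone}
For vectors $a,b$ and a matrix $Z$ over $\F_\ell$, the function $\psi(a,b,Z)=\ell^{-\rank(Z+ab^{\mathsf T})}$ has spectral norm at most $\ell$.
\end{claim}
\begin{proof}
For uniform vectors $u$ and $w$, we have $\psi=\E_{u,w}\,\chi(u^{\mathsf T}Zw)\,\chi\big((u^{\mathsf T}a)(b^{\mathsf T}w)\big)$. The function $(\alpha,\beta)\mapsto\chi(\alpha\beta)$ on $\F_\ell^2$ has $\ell^2$ Fourier coefficients, each of absolute value $1/\ell$.
\end{proof}

\begin{example}[Tensor code]\label{ex:tensor}
The map $\Pi(P,P')=P\otimes P'$ is a product code of length $\Delta^2$. For $\ell=2$ and any integer $t\ge1$, the power $\psi^t$ is a $(2^{-t},2^t)$-test for its graph.
\end{example}

This code is too long for Theorem~\ref{thm:rank}. Its test is also too expensive. The function $\Lambda_{n,k}$ is polynomially large outside the promise, so we need polynomially small error at subpolynomial norm. We solve both problems by keeping only a small part of the tensor product of two Reed--Muller codewords.

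\begin{lemma}\label{lem:code}
For all large $\Delta$, there is a product code of order $\Delta$ and length $\Delta^{1+o(1)}$ whose graph has a $(\Delta^{-2},\Delta^{o(1)})$-test.
\end{lemma}

Set
\[
j=\lceil(\log\Delta)^{1/5}\rceil,\qquad\ell=2^j,\qquad D=\lfloor\ell/(4j^{10})\rfloor,\qquad e=j^3,
\]
and let $v$ be the least integer with $D^v\ge\Delta$. For large $\Delta$ we have $v\le2j^4$, and consequently
\[
2v^2D\le\ell/2\qquad\text{and}\qquad\ell^v\le(8j^{10})^vD\Delta=\Delta^{1+o(1)}.
\]
By writing exponents in base $D$, associate to $P\in\F_2^\Delta$ the $v$-variate polynomial $\widetilde P$ with individual degrees less than $D$ and $\widetilde P(T,T^D,\dots,T^{D^{v-1}})=P(T)$.

A \emph{step} is a vector $\lambda\cdot(1,\tau,\dots,\tau^{v-1})\in\F_\ell^v$ with $\lambda,\tau\in\F_\ell$. In a random step, $\lambda$ and $\tau$ are uniform. Let $\Gamma_i$ be the set of sums of $i$ steps, and note that $0\in\Gamma_i$. Define
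\[
\Pi(P,P')=\big(\widetilde P(x)\,\widetilde{P'}(x')\big)_{x,x'\in\F_\ell^v\,:\ x+x'\in\Gamma_{2e}}.
\]
The length is at most $j\ell^{v+4e}=\Delta^{1+o(1)}$ bits. The entries with $x=x'$ determine $\widetilde P\widetilde{P'}$ by interpolation, and substitution then gives $PP'$. Both operations are linear, so $\Pi$ is a product code.

Let $\mathcal H$ be the linear span of the image of $\Pi$. For an array $E$ with the same index set as $\Pi(P,P')$, and a point $z\in\F_\ell^v$, the \emph{block} of $E$ at $z$ is the matrix
\[
E^z=\big(E(z+s,z+s')\big)_{s,s'\in\Gamma_e}.
\]
A typical entry lies in many blocks with nearly independent centers. This pattern is suggested by Conlon's hypergraph expanders \cite{Con19}, and it spreads any error over almost all blocks.

\begin{claim}\label{claim:blocks}
If $E\in\mathcal H$ is nonzero, then $\Pr_z[E^z=0]\le2^{-e}$.
\end{claim}
\begin{proof}
Let $\mathcal Z=\{z:E^z=0\}$ have density $\eta>0$. Draw a uniform $x$ and independent random steps $s_1,\dots,s_{2e}$, and put $x'=x+\sum_is_i$. As a function of $x$ and the parameters of the steps, $E(x,x')$ is a polynomial of total degree at most $2v^2D\le\ell/2$. This holds on the image of $\Pi$, and so on its span. The polynomial is nonzero, so the Schwartz--Zippel lemma gives $\Pr[E(x,x')\neq0]\ge1/2$.

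For $I\subseteq[2e]$ of size $e$, let $z_I=x+\sum_{i\in I}s_i$. Both $x$ and $x'$ lie in $z_I+\Gamma_e$. Thus $E(x,x')\ne0$ implies that no $z_I$ lies in $\mathcal Z$. If $Y$ is the fraction of sets $I$ with $z_I\in\mathcal Z$, then $\E Y=\eta$ and $\Pr[Y=0]\ge1/2$.

For $w\neq0$ and a random step $s$, the mean of $\chi(w^{\mathsf T}s)$ is the probability that $\tau$ is a root of a fixed nonzero polynomial of degree less than $v$. It therefore lies in $[0,1/10]$. The point $z_I$ is uniform and independent of the steps, and $z_I+z_{I'}$ is a sum of $|I\triangle I'|$ independent steps. Expanding $\one_{\mathcal Z}$ in characters and using Parseval, we see that the events $z_I\in\mathcal Z$ and $z_{I'}\in\mathcal Z$ have covariance at most $\eta\,10^{-|I\triangle I'|}$. Hence, for large $e$,
\[
\Var Y\le\eta\cdot\frac{(11/10)^{2e}}{\binom{2e}{e}}\le\eta\,2^{-e-1}.
\]
Chebyshev's inequality now gives $1/2\le\Var Y/\eta^2\le2^{-e-1}/\eta$.
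\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
Given a triple $(P,P',Z)$, let $E=Z+\Pi(P,P')$ and $\psi_z=\ell^{-\rank E^z}$. The block of $\Pi(P,P')$ at $z$ is $ab^{\mathsf T}$, where $a$ is linear in $P$ and $b$ is linear in $P'$. By Claim~\ref{claim:rankone}, $\psi_z$ has spectral norm at most $\ell$. We cancel its largest values other than $1$ by setting
\[
\phi_z=\prod_{i=1}^j\frac{\psi_z-\ell^{-i}}{1-\ell^{-i}}.
\]
(Polynomials with roots in a geometric progression also appear in work on the rank problem \cite{SS24}.) The denominators have product at least $1/2$, so $\phi_z$ has spectral norm at most $2(\ell+1)^j\le2^{2j^2}$. We have $\phi_z=1$ if $E^z=0$, and $\phi_z=0$ if $1\le\rank E^z\le j$. For larger rank,
\[
|\phi_z|\le2\prod_{i=1}^j\ell^{-i}\le2\cdot2^{-j^3/2}.
\]

Let $\phi=\one_{\mathcal H}(Z)\cdot\E_z\phi_z$, which equals $1$ on the graph. Off the graph, either $Z\notin\mathcal H$ and $\phi=0$, or $E$ is a nonzero element of $\mathcal H$. In the latter case, Claim~\ref{claim:blocks} gives
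\[
|\phi|\le2^{-j^3}+2\cdot2^{-j^3/2}\le2^{-j^3/3}.
\]
Therefore $\phi^{6j^2}$ is a test with error at most $2^{-2j^5}\le\Delta^{-2}$ and spectral norm at most $2^{12j^4}=\Delta^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $n=2^{l^2}$ with $l$ large. For $\CC=\RR$, let $k$ be the largest even integer below $\alpha_0\sqrt n$. For $\CC=\QQ$, let $k=2$. In both cases $\CC(\GH_{n,k})=\Omega(n)$, by Facts~\ref{fact:RY} and~\ref{fact:quantum}.

Apply Theorem~\ref{thm:total} to $\GH_{n,k}$ with the circuit of Lemma~\ref{lem:circuit} and the code of Lemma~\ref{lem:code}. Then $n\le\Delta\le n^{1+o(1)}$ and $N\le n^{1+o(1)}$. The resulting total function has complexity $\Omega(n)$, and $S$ has an $(n^{-2},n^{o(1)})$-test $\phi$.

By Remark~\ref{rmk:product}, the total function equals $\Lambda_{n,k}\cdot\one_S$. Since $|\Lambda_{n,k}|\le n$, it is within $1/n$ of $\Lambda_{n,k}\cdot\phi$, which has spectral norm at most $(n/k)\,n^{o(1)}$. By Fact~\ref{fact:sparse}, its $\eps$-approximate rank is at most
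\[
(n/k)^2\cdot n^{o(1)}\cdot(2n+N)=n^{3+o(1)}/k^2 .
\]
The two choices of $k$ give $F$ and $F'$.
\end{proof}

\section{Bounded correlations}\label{sec:norm}
The $\gamma_2$ norm does not charge for input length, so we can return to the tensor code. The only remaining loss comes from the large values of $\Lambda_{n,k}$ outside the promise. Removing them gives the precise form of Theorem~\ref{thm:norminf}.

\begin{theorem}\label{thm:norm}
For all large $n$ divisible by $8$, there are total functions $F$ and $F'$ on $n^{O(1)}$-bit inputs such that $\RR(F)=\Omega(n)$ and $\QQ(F')=\Omega(n)$, while for every $0<\eps<1/2$,
\[
\gamma_2^\eps(F)=O(\sqrt n/\eps)\qquad\text{and}\qquad\gamma_2^\eps(F')=O(n/\eps).
\]
\end{theorem}

Choose $\CC$ and $k$ as in the proof of Theorem~\ref{thm:rank}, so that $2\le k\le\sqrt n$ and $\CC(\GH_{n,k})=\Omega(n)$. Let $n'=n^4$ and $k'=kn^3$. In dimension $n'$, correlations above $4k'$ are far rarer than correlation $k'$. We can therefore apply Lemma~\ref{lem:sample} once more.

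\begin{claim}\label{claim:bounded}
There are $U,U'\subseteq\F_2^{n'}$ such that $|\cor(x,y)|\le4k'$ on $U\times U'$, and the restriction $f$ of $\GH_{n',k'}$ to $U\times U'$ has $\CC(f)=\Omega(n)$.
\end{claim}
\begin{proof}
Repeating each coordinate $n^3$ times reduces $\GH_{n,k}$ to $\GH_{n',k'}$. So for $c=\CC(\GH_{n,k})-1$, the latter function has a witness $W$ with $\val_c(W)\le1/3$, and $d\le2^{4n+5}$. The value is convex, and it is unchanged when an isometry of the cube is applied to both inputs. By averaging, we may assume that $W$ is constant on the $1$-inputs and on the $0$-inputs. Each row and column has
\[
g=\binom{n'}{(n'+k')/2}
\]
inputs of each kind. Hence the row norms sum to at most $g^{-1/2}$, as do the column norms.

Mark the entries with $|\cor(x,y)|>4k'$, and put $t=k'^2/n'=k^2n^2\in[4n^2,n^3]$. By Hoeffding's inequality, each row has at most $g_0=2^{n'+1}\exp(-8t)$ marked entries, and $g_0\ge1$ for large $n$. The entropy estimate for binomial coefficients gives $g\ge2^{n'}\exp(-t)/(n'+1)$. Thus
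\[
\frac g{g_0}\ge\frac{\exp(28n^2)}{2(n^4+1)}\ge10^9d^3
\]
for large $n$. The claim follows from Lemma~\ref{lem:sample} and Fact~\ref{fact:minimax}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Apply Theorem~\ref{thm:total} to the function $f$ of Claim~\ref{claim:bounded}. Use $m=60n'$, the tensor code, and a boolean circuit of polynomial size that outputs $0$ exactly when $|\cor(x,y)|=k'$. The resulting total function has complexity $\Omega(n)$ and equals $\Lambda_{n',k'}\cdot\one_S$.

By Example~\ref{ex:tensor}, the set $S$ has an $(\eps/3,6/\eps)$-test $\phi$. Since $|\Lambda_{n',k'}|\le5/2$ on $U\times U'$, the product $\Lambda_{n',k'}\cdot\phi$ is within $\eps$ of the total function. Its spectral norm is at most
\[
\frac{n'}{k'}\cdot\frac6\eps=\frac{6n}{k\eps}.
\]
The two choices of $k$ give $F$ and $F'$.
\end{proof}

Together with \eqref{eq:LS}, this shows that $\RR(F)=\Theta(n)$ and $\gamma_2^{1/3}(F)=\Theta(\sqrt n)$, which is Theorem~\ref{thm:norminf}.

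\section{Conclusion}\label{sec:conc}
For the approximate $\gamma_2$ norm, the largest possible randomized complexity of a total function is now known up to a constant factor. For approximate rank we prove only lower bounds, and we do not resolve Problem~\ref{prob:lovett}. Our estimate of the rank cannot give an exponent above $1/2$: Fact~\ref{fact:sparse} yields rank about $L^2N$, while the randomized complexity is $O(\min(L^2,N))$. For quantum protocols, the right exponent lies between $1/3$ and the upper bound $1/2$ of \cite{GS19}.

Two further limitations come from Lemma~\ref{lem:sample}. The sets of rows and columns are random, so our functions are not explicit, and they are only submatrices of XOR functions. The lemma also needs strategies of bounded dimension, which is why our quantum bounds do not allow prior entanglement. It would be interesting to remove either restriction.

\begin{thebibliography}{CCXY18}

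\bibitem[ABB+16]{ABB16}
Anurag Anshu, Aleksandrs Belovs, Shalev Ben-David, Mika G\"o\"os, Rahul Jain, Robin Kothari, Troy Lee, and Miklos Santha, \emph{Separations in communication complexity using cheat sheets and information complexity}, FOCS, 2016.

\bibitem[ABT19]{ABT19}
Anurag Anshu, Naresh Goud Boddu, and Dave Touchette, \emph{Quantum log-approximate-rank conjecture is also false}, FOCS, 2019.

\bibitem[ALM+98]{ALM98}
Sanjeev Arora, Carsten Lund, Rajeev Motwani, Madhu Sudan, and Mario Szegedy, \emph{Proof verification and the hardness of approximation problems}, Journal of the ACM \textbf{45} (1998), no.~3.

\bibitem[BBC+19]{BBC19}
Dan Boneh, Elette Boyle, Henry Corrigan-Gibbs, Niv Gilboa, and Yuval Ishai, \emph{Zero-knowledge proofs on secret-shared data via fully linear PCPs}, CRYPTO, 2019.

\bibitem[BHHS11]{BHHS11}
Boaz Barak, Moritz Hardt, Thomas Holenstein, and David Steurer, \emph{Subsampling mathematical relaxations and average-case complexity}, SODA, 2011.

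\bibitem[BS92]{BS92}
Jehoshua Bruck and Roman Smolensky, \emph{Polynomial threshold functions, $AC^0$ functions, and spectral norms}, SIAM Journal on Computing \textbf{21} (1992), no.~1.

\bibitem[CCXY18]{CCXY18}
Ignacio Cascudo, Ronald Cramer, Chaoping Xing, and Chen Yuan, \emph{Amortized complexity of information-theoretically secure MPC revisited}, CRYPTO, 2018.

\bibitem[CGS21]{CGS21}
Arkadev Chattopadhyay, Ankit Garg, and Suhail Sherif, \emph{Towards stronger counterexamples to the log-approximate-rank conjecture}, FSTTCS, 2021. arXiv:2009.02717.

\bibitem[CMS20]{CMS20}
Arkadev Chattopadhyay, Nikhil S. Mande, and Suhail Sherif, \emph{The log-approximate-rank conjecture is false}, Journal of the ACM \textbf{67} (2020), no.~4.

\bibitem[Con19]{Con19}
David Conlon, \emph{Hypergraph expanders from Cayley graphs}, Israel Journal of Mathematics \textbf{233} (2019).

\bibitem[CR12]{CR12}
Amit Chakrabarti and Oded Regev, \emph{An optimal lower bound on the communication complexity of gap-Hamming-distance}, SIAM Journal on Computing \textbf{41} (2012), no.~5.

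\bibitem[DF12]{DF12}
Stefan Dziembowski and Sebastian Faust, \emph{Leakage-resilient circuits without computational assumptions}, TCC, 2012.

\bibitem[FS02]{FS02}
Uriel Feige and Gideon Schechtman, \emph{On the optimality of the random hyperplane rounding technique for MAX CUT}, Random Structures \& Algorithms \textbf{20} (2002), no.~3.

\bibitem[Gav26]{Gav26}
Dmytro Gavinsky, \emph{On the quantum communication complexity of total functions}, arXiv:2608.18784 (2026).

\bibitem[GIM+16]{GIM16}
Vipul Goyal, Yuval Ishai, Hemanta K. Maji, Amit Sahai, and Alexander A. Sherstov, \emph{Bounded-communication leakage resilience via parity-resilient circuits}, FOCS, 2016.

\bibitem[GOS12]{GOS12}
Jens Groth, Rafail Ostrovsky, and Amit Sahai, \emph{New techniques for noninteractive zero-knowledge}, Journal of the ACM \textbf{59} (2012), no.~3.

\bibitem[Gro97]{Gro97}
Vince Grolmusz, \emph{On the power of circuits with gates of low $L_1$ norms}, Theoretical Computer Science \textbf{188} (1997).

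\bibitem[GS19]{GS19}
Anna G\'al and Ridwan Syed, \emph{Upper bounds on communication in terms of approximate rank}, Electronic Colloquium on Computational Complexity, 2019.

\bibitem[HHLO24]{HHLO24}
Hamed Hatami, Kaave Hosseini, Shachar Lovett, and Anthony Ostuni, \emph{Refuting approaches to the log-rank conjecture for XOR functions}, ICALP, 2024, pp.~82:1--82:11.

\bibitem[Kre95]{Kre95}
Ilan Kremer, \emph{Quantum communication}, Master's thesis, Hebrew University of Jerusalem, 1995.

\bibitem[LeS09]{LeeS09}
Troy Lee and Adi Shraibman, \emph{Lower bounds in communication complexity}, Foundations and Trends in Theoretical Computer Science \textbf{3} (2009), no.~4.

\bibitem[LG26]{LG26}
Fran\c{c}ois Le Gall, \emph{Improved separations between quantum and classical communication complexity of total functions}, arXiv:2609.16726 (2026).

\bibitem[LiS09]{LS09}
Nati Linial and Adi Shraibman, \emph{Lower bounds in communication complexity based on factorization norms}, Random Structures \& Algorithms \textbf{34} (2009), no.~3.

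\bibitem[Lov14]{Lov14}
Shachar Lovett, \emph{Recent advances on the log-rank conjecture in communication complexity}, arXiv:1403.8106 (2014).

\bibitem[Lov16]{Lov16}
Shachar Lovett, \emph{Communication is bounded by root of rank}, Journal of the ACM \textbf{63} (2016), no.~1.

\bibitem[Mau16]{Mau16}
Andreas Maurer, \emph{A vector-contraction inequality for Rademacher complexities}, ALT, 2016.

\bibitem[NW99]{NW99}
Ashwin Nayak and Felix Wu, \emph{The quantum query complexity of approximating the median and related statistics}, STOC, 1999.

\bibitem[Pat92]{Pat92}
Ramamohan Paturi, \emph{On the degree of polynomials that approximate symmetric boolean functions}, STOC, 1992.

\bibitem[Raz03]{Raz03}
Alexander A. Razborov, \emph{Quantum communication complexity of symmetric predicates}, Izvestiya: Mathematics \textbf{67} (2003), no.~1.

\bibitem[RY22]{RY22}
Anup Rao and Amir Yehudayoff, \emph{Anti-concentration and the exact gap-Hamming problem}, SIAM Journal on Discrete Mathematics \textbf{36} (2022), no.~2. arXiv:2201.01374.

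\bibitem[SdW19]{SdW19}
Makrand Sinha and Ronald de Wolf, \emph{Exponential separation between quantum communication and logarithm of approximate rank}, FOCS, 2019.

\bibitem[SS24]{SS24}
Alexander A. Sherstov and Andrey A. Storozhenko, \emph{The communication complexity of approximating matrix rank}, FOCS, 2024.

\bibitem[WW26]{WW26}
Haoyu Wang and Pei Wu, \emph{Efficient randomized communication without large monochromatic rectangles}, arXiv:2609.20763 (2026).

\bibitem[Yao93]{Yao93}
Andrew Chi-Chih Yao, \emph{Quantum circuit complexity}, FOCS, 1993.

\end{thebibliography}

\end{document}
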